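\documentclass[reqno,a4paper]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\thr}{\varsigma}
\newcommand{\sloc}{\mathrm{sloc}}
\newcommand{\tc}{\,:\,}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Multipliers of sub-Laplacians on surfaces]{A dichotomy for spectral multipliers\\ of sub-Laplacians on surfaces}
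\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mihlin--H\"ormander threshold of a generic sub-Laplacian on a closed surface equals half the topological dimension if and only if its characteristic set is symplectic. Otherwise the threshold lies between $Q/2-1/4$ and $Q/2$, where $Q \in \{3,4\}$ is the homogeneous dimension. No symmetry is assumed, and the sufficiency of the symplectic condition holds in every dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The aim of this paper is to decide, for a generic sub-Laplacian on a closed surface, whether a multiplier theorem holds with the same order of smoothness as in the Euclidean plane. By a sub-Laplacian we mean an operator
\begin{equation}\label{eq:L}
L = \sum_{j=1}^N X_j^* X_j
\end{equation}
on a closed connected manifold $M$ of dimension $d$. Here the $X_j$ are smooth real vector fields satisfying H\"ormander's bracket condition, and adjoints are taken with respect to a smooth positive measure $\mu$. Fix a nonzero $\chi_0 \in C^\infty_c(0,\infty)$ and set, for $F : [0,\infty) \to \mathbb{C}$,
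\[
\|F\|_{s,\sloc} = \sup |F| + \sup_{t>0} \| \chi_0 \, F(t\,\cdot) \|_{C^s}.
\]
The \emph{threshold} $\thr(L)$ is the infimum of the $s>0$ such that $F(L)$ is of weak type $(1,1)$, with norm at most a multiple of $\|F\|_{s,\sloc}$. For $1<p<\infty$ we define $\thr_p(L)$ in the same way by means of the $L^p$ operator norm. By interpolation and duality, $\thr_p(L) = \thr_{p'}(L) \leq \thr(L)$.

It is known that
\begin{equation}\label{eq:known}
d/2 \leq \thr(L) \leq Q/2,
\end{equation}
where $Q$ is the homogeneous dimension, that is, the doubling exponent of the sub-Riemannian balls. The upper bound goes back to Christ and to Mauceri and Meda on stratified groups \cite{Christ,MaMe}; see \cite{DOS} for the present generality. The lower bound is due to Martini, M\"uller and Nicolussi Golo \cite{MMN}. Hebisch \cite{Hebisch} and M\"uller and Stein \cite{MuSt} found that the threshold is $d/2$ on the Heisenberg groups, and it has since been a central problem to understand how general this phenomenon is. Further instances are $\mathrm{SU}(2)$ \cite{CoSi}, the flat Grushin operators \cite{MaMu} and the Engel group \cite{HanYang}.

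In dimension two, the value $d/2=1$ was obtained by Casarino, Ciatti and Martini for the Grushin sphere \cite{CCM1}, and by Dall'Ara and Martini for a large class of operators $-\partial_x^2-V(x)\partial_y^2$ on the plane \cite{DM1,DM2}. The uniform bounds for ultraspherical polynomials in \cite{CCM2} served to extend the first of these results to Grushin operators on $\mathbb{S}^d$ that are singular on a $k$-dimensional sphere; the resulting theorem is sharp if $2k \leq d$ \cite{CCM3}. All these sharp results rest on a group of symmetries, which reduces the problem to the analysis of special functions or of Schr\"odinger operators. Thus they do not cover even small perturbations of the Grushin sphere. Here we dispense with symmetry, and find that the answer depends on a symplectic invariant.

Let $a_j(x,\xi) = \langle \xi, X_j(x) \rangle$, let $a = \sum_j a_j^2$ be the principal symbol of $L$, and let $\Sigma = \{a=0\} \subseteq T^*M \setminus 0$ be the characteristic set. We call $L$ \emph{nondegenerate} if $\Sigma$ is a submanifold, possibly empty or with components of different dimensions, and the kernel of the Hessian of $a$ along $\Sigma$ is $T\Sigma$.

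If $d=2$ and $L$ is nondegenerate, then the singular set $Z \subseteq M$, over which $L$ is not elliptic, consists of finitely many \emph{isolated points} and closed curves. A point on one of these curves is a \emph{Grushin point} if the line spanned by the $X_j$ is transversal to $Z$ there, and a \emph{tangency point} otherwise. The manifold $\Sigma$ is symplectic exactly over the Grushin points (see Section \ref{s:geometry}). Moreover, $Q-1$ is the \emph{step} of $L$, the least length of the brackets needed to span $TM$ everywhere.

For each $N \geq 2$, Thom's transversality theorem shows that $L$ is nondegenerate and of step at most $3$ for an open dense set of $N$-tuples of vector fields on a surface. Indeed, the $2 \times N$ matrices of rank one have codimension $N-1$. For $N=2$ one gets the generic almost-Riemannian surfaces of \cite{ABS}, for $N=3$ one gets isolated points, and for $N \geq 4$ the set $Z$ is empty.

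We can now state our main result. In the sequel $A \lesssim B$ means that $A/B$ is bounded above, and $A \simeq B$ that it is bounded above and below by positive constants; subscripts draw attention to parameters on which the bounds depend.

\begin{theorem}\label{thm:main}
Let $L$ be a nondegenerate sub-Laplacian of step at most $3$ on a closed surface.
\begin{enumerate}[label=(\roman*)]
\item If all the points of $Z$ are Grushin points, then $\thr(L)=1$.
\item Otherwise
\[
Q/2-1/4 \leq \thr(L) \leq Q/2,
\]
where $Q=4$ if there is a tangency point and $Q=3$ if there is none. In addition, $\thr_p(L) \geq (Q-1/2)\,|1/p-1/2|$ for all $p \in (1,\infty)$.
\end{enumerate}
In particular, $\thr(L)=d/2$ if and only if $\Sigma$ is symplectic.
\end{theorem}

For example, on the torus $(\RR/2\pi\ZZ)^2$ take
\[
X_1 = \partial_x, \qquad X_2 = (\sin x + b \sin y)\,\partial_y .
\]
Then $\thr(L)=1$ if $|b|<1$, while $7/4 \leq \thr(L) \leq 2$ if $|b|>1$. Without the restriction on the step, $\thr(L)$ can be arbitrarily large on a surface (Corollary \ref{cor:unbounded}).

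Part (i) is a special case of a result in arbitrary dimension, for the class of operators whose hypoellipticity was studied by Sj\"ostrand and Boutet de Monvel \cite{Sj,BdM}.

\begin{theorem}\label{thm:symplectic}
Let $L$ be a nondegenerate sub-Laplacian on a closed manifold of dimension $d$. If $\Sigma$ is symplectic, then $\thr(L)=d/2$.
\end{theorem}

The hypothesis is unaffected if $a$ is replaced by a comparable symbol. It holds whenever, locally, $a$ is elliptic or $a \simeq |\xi|^2+|x|^2|\eta|^2$ in coordinates $(x,y) \in \RR^{d-k} \times \RR^k$, as is the case for the operators of \cite{CCM3}. It also holds on contact manifolds.

The two parts of Theorem \ref{thm:main} reflect two behaviours of waves whose frequency is much larger than the square root of their energy. When $\Sigma$ is symplectic, such waves drift slowly and keep their frequency, a picture familiar from \cite{Melrose,CHT}. We capture this without any parametrix, by taking iterated commutators with operators whose Hamilton flow preserves $\Sigma$. The use of iterated commutators is in the spirit of \cite{JMP}, the passage through a bounded function of $L$ is as in \cite{Hulanicki}, and the final step is a variant of the weighted Cauchy--Schwarz argument of \cite{Hebisch,CoSi}.

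At the other singular points a geodesic of infinite length emerges from $Z$, and the curvature along it is large and positive (compare \cite{BCG} for tangency points). It guides a Gaussian beam, in the sense of \cite{Ralston}, whose frequency falls and whose volume grows exponentially in time. At energy $\lambda^2$ the beam takes a time of order $\log \lambda$ to escape. For this reason the obstruction is not detected by the nilpotent approximations, which are $-\partial_x^2-x^2\partial_y^2$ and $-\partial_x^2-x^4\partial_y^2$ and have threshold $1$ \cite{DM1}.

We do not determine the exact value of $\thr(L)$ in case (ii). Also, we measure smoothness by H\"older norms, whereas \cite{CCM1,CCM3,DM2} obtain conditions of $L^2$ Sobolev type. Our lower bounds apply a fortiori to the latter, but we do not claim the upper bounds in that form.

Theorem \ref{thm:symplectic} will be deduced from Propositions \ref{prp:low} and \ref{prp:weights}, and the second part of Theorem \ref{thm:main} from Proposition \ref{prp:escape}.

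\section{Notation and preliminaries}\label{s:notation}

Let $\varrho$ be the sub-Riemannian distance and $B(z,r)$ its balls. By \cite{NSW}, for $r \leq 1$ the volume $\mu(B(z,r))$ is comparable to a polynomial in $r$, whose coefficients are the absolute values of determinants of brackets of the $X_j$ at $z$. On a surface, some $X_j$ is nonzero at each point. Hence the terms of degree greater than the step plus one may be discarded, which gives the value of $Q$ stated above.

The heat kernel of $L$ satisfies Gaussian upper bounds \cite{JSC}. So the upper bound in \eqref{eq:known} follows from \cite[Theorem 3.1]{DOS}. Moreover, by \cite[Lemma 4.3]{DOS} and the Cauchy--Schwarz inequality, there is $n_0$ such that
\begin{equation}\label{eq:standard}
\int_M |F(h^2L)\delta_z| \, (1+\varrho(\cdot,z)/h)^n \,d\mu \lesssim_n \|F\|_{C^{n+n_0}}
\end{equation}
for all $n \in \NN$, $h \in (0,1]$, $z \in M$ and $F$ supported in $[1/4,4]$.

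For $R \geq 2$, we say that $F$ is \emph{$R$-regular} if it is supported in $[1/4,4]$ and $|F^{(j)}| \lesssim_j R^j$ for all $j \in \NN$. The following reduction is standard.

\begin{lemma}\label{lem:reduction}
Suppose that there is $C>0$ such that, for all $\epsilon \in (0,1)$,
\begin{equation}\label{eq:goal}
\int_{B(z,hR^{1+\epsilon})} |F(h^2L)\delta_z| \,d\mu \lesssim_\epsilon R^{d/2+C\epsilon},
\end{equation}
uniformly in $z \in M$, $h \in (0,1]$, $R \geq 2$ and $R$-regular $F$. Then $\thr(L) \leq d/2$.
\end{lemma}

\begin{proof}
Use \eqref{eq:standard} with $n$ large outside the ball. This gives
\[
\int_M |F(h^2L)\delta_z| \, (1+\varrho(\cdot,z)/h)^\epsilon \,d\mu \lesssim_\epsilon R^{d/2+(C+2)\epsilon}.
\]
Let $s>d/2$. A function $F \in C^s$ supported in $[1/2,2]$ can be written as $\|F\|_{C^s} \sum_{l \geq 1} 2^{-ls} F_l$, with $F_l$ $2^l$-regular. So, for such $F$ and small $\epsilon$, the last integral is $\lesssim \|F\|_{C^s}$.

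Let now $\|F\|_{s,\sloc} \leq 1$. Up to a smoothing operator of finite rank, $F(L) = \sum_{j \geq 0} F_j(2^{-j}L)$, where the $F_j$ are supported in $[1/2,2]$ and bounded in $C^s$. For all $r>0$,
\[
\sum_j \int_{\varrho(\cdot,z) > r} |F_j(2^{-j}L)(1-e^{-r^2L})\delta_z| \,d\mu
\lesssim \sum_j \frac{\min\{1,2^j r^2\}}{(1+2^{j/2}r)^{\epsilon}} \lesssim 1 .
\]
For an $L^2$-bounded operator this condition implies the weak type $(1,1)$ bound, by \cite[Theorem 1]{DuMc}.
\end{proof}

We shall use the classes $\Psi^m_h$, $h \in (0,1]$, of semiclassical pseudodifferential operators with symbols in $S^m_{1,0}(T^*M)$; see \cite[Chapter 14]{Zworski}. Operators may depend on further parameters, and membership in a class always includes uniform bounds. Recall that $\Psi^m_h$ maps the semiclassical Sobolev space $H^m_h$ to $L^2$. Recall also that, if $A \in \Psi_h^m$ and $A' \in \Psi_h^{m'}$, then $ih^{-1}[A,A'] \in \Psi_h^{m+m'-1}$, and its principal symbol is the Poisson bracket of those of $A$ and $A'$.

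Set $D_j = -ihX_j \in \Psi_h^1$, and write $D^\alpha$ for a product of $|\alpha|$ of these operators. Let $\cP_m$ be the class of the sums $\sum_{|\alpha| \leq m} B_\alpha D^\alpha$ with $B_\alpha \in \Psi^0_h$, and let $\cP = \bigcup_m \cP_m$. Since $[D_j,\Psi^0_h] \subseteq h\Psi^0_h$, we have $\cP_m \cP_{m'} \subseteq \cP_{m+m'}$, and $\cP_m$ is closed under adjoints. For $m \in \ZZ$, let $\cH^m$ be the Hilbert space with norm $\|(1+h^2L)^{m/2}u\|_2$. The maximal hypoellipticity estimates of Rothschild and Stein \cite{RS} give $\|X^\alpha u\|_2 \lesssim \|(1+L)^{|\alpha|/2}u\|_2$. Therefore $\|u\|_{\cH^m} \simeq \sum_{|\alpha| \leq m} \|D^\alpha u\|_2$ for $m \in \NN$, uniformly in $h$. By this and duality,
\begin{equation}\label{eq:Pbounded}
\|P\|_{\cH^m \to \cH^{m-k}} \lesssim 1 \qquad (P \in \cP_k,\ m \in \ZZ).
\end{equation}

Finally, we fix a Riemannian metric on $M$ with volume $\mu$. Its nonnegative Laplacian is denoted by $\Delta$, and the usual Sobolev spaces by $H^k$.

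\section{Results from symplectic and Riemannian geometry}\label{s:geometry}

The symplectic hypothesis enters only through the next lemma. Its proof is Dirac's construction of functions whose flow preserves a set of constraints \cite{Dirac}. Homogeneous functions are understood to be smooth on $T^*M \setminus 0$.

\begin{lemma}\label{lem:dirac}
Assume that $L$ is nondegenerate and $\Sigma$ is symplectic. Then the $X_j$ and the $[X_j,X_k]$ span $TM$. Moreover, there are functions $m_{jk}$, homogeneous of degree $-1$, with the following property. If $b$ is homogeneous of degree $1$ and
\begin{equation}\label{eq:sharp}
b^\sharp = b - \sum_{j,k} a_j \, m_{jk} \, \{b,a_k\},
\end{equation}
then $\{b^\sharp,a_l\} = \sum_j b_{lj} a_j$ for all $l$, where the $b_{lj}$ are homogeneous of degree $0$ and depend linearly and continuously on $b$.
\end{lemma}

\begin{proof}
On $\Sigma$ the Hessian of $a$ is $2\sum_j da_j^2$, so $T\Sigma = \bigcap_j \ker da_j$. The Hamilton fields of the $a_j$ therefore span the symplectic orthogonal of $T\Sigma$, which is a complement of $T\Sigma$. Consequently, at each point of $\Sigma$, the matrix $\Omega_{lj} = \{a_j,a_l\}$ has the same range as the map $v \mapsto (da_l(v))_l$, and its rank is the codimension of $\Sigma$. This codimension is positive by the bracket condition. So no nonzero covector annihilates all the $X_j$ and $[X_j,X_k]$.

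As the rank is locally constant, the Moore--Penrose inverse of $\Omega$ is smooth on $\Sigma$. Let $(m_{jk})$ be a homogeneous extension of it. The vector $(\{b,a_k\})_k$ lies in the range of $\Omega$, whence $\{b^\sharp,a_l\}=0$ on $\Sigma$. Near any point of $\Sigma$ some of the $a_j$ are defining functions for $\Sigma$. The conclusion follows from Taylor's formula and a partition of unity on the cosphere bundle.
\end{proof}

In the rest of this section $d=2$. We first recall the normal coordinates of \cite{ABS}. Take a smooth curve, parametrised by $y$, on whose conormal bundle $a \neq 0$; there is one through every point. Solve $a(dx)=1$ locally, with $x=0$ on the curve. The field $X = \sum_j (X_jx)X_j$ satisfies $Xx=1$, and we extend $y$ so that $Xy=0$. In the coordinates $(x,y)$ we have $X=\partial_x$ and
\begin{equation}\label{eq:normalcoord}
a = \xi^2 + V(x,y)\,\eta^2, \qquad V = \sum_j (X_jy)^2 .
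\end{equation}
Thus $Z = \{V=0\}$ and $\Sigma = \{\xi=V=0,\ \eta \neq 0\}$. Outside $Z$ the geometry is Riemannian, with metric $dx^2+V^{-1}dy^2$.

Nondegeneracy means that $Z$ is a submanifold on which $V$ vanishes exactly to second order. Over an isolated point, $\Sigma$ is one-dimensional and so is not symplectic. Near a curve in $Z$ we have $V=f_0^2$ with $df_0 \neq 0$. Each $X_jy$ is then a smooth multiple of $f_0$, and the $X_j$ generate the same module as $\partial_x$ and $f_0\partial_y$. Here $\Sigma$ is symplectic exactly where $\{\xi,f_0\eta\} \neq 0$, that is, where $\partial_xf_0 \neq 0$. These are the Grushin points. At a tangency point $\partial_x f_0=0$ and $\partial_y f_0 \neq 0$. The brackets of length at most $2$ do not span there, and those of length at most $3$ do if and only if $\partial_x^2f_0 \neq 0$. At isolated points and Grushin points, brackets of length at most $2$ suffice.

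We now choose the initial curve to be a geodesic to infinite order.

\begin{lemma}\label{lem:normalform}
Let $L$ be nondegenerate and of step at most $3$. Near an isolated point, respectively a tangency point, and after multiplying $L$ by a positive constant, there are coordinates centred at the point in which \eqref{eq:normalcoord} holds with
\[
V = y^2+e(y)\,x+\alpha(x,y)\,x^2, \quad \text{respectively} \quad V = \bigl(y+e(y)\,x+\tfrac12\alpha(x,y)\,x^2\bigr)^2 .
\]
Here $\alpha$ and $e$ are smooth, $\alpha(0,0)=1$, and $e$ vanishes to infinite order at $0$.
\end{lemma}

\begin{proof}
Start from any normal coordinates centred at the point, and consider a curve $x=c(y)$ with $c(0)=0$. In both cases $V(c(y),y)=f(y)^2$, with $f$ smooth, $f(0)=0$ and $f'(0)>0$. Set $S=(1+f^2c'^2)^{1/2}$. The first variation of the length $\int (c'^2+V^{-1})^{1/2}\,dy$ shows that, for small $y>0$, the geodesic curvature of the curve is $\pm \cE(c)/(2f^2S)$, where
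\[
\cE(c) = \partial_xV(c(y),y) + 2f^3S\,(fc'/S)' .
\]

Replace $c$ by $c+\gamma y^n$, with $n \geq 1$ and $\gamma \in \RR$. Then $f$ and $fc'$ change by $\bigO(y^n)$. So the second term of $\cE(c)$, which is $\bigO(y^3)$, changes by $\bigO(y^{n+2})$. At an isolated point, the first term is $\bigO(y)$ and changes by $\gamma\,\partial_x^2V(0,0)\,y^n+\bigO(y^{n+1})$. At a tangency point, the first term is $2f_0\,\partial_xf_0 = \bigO(y^2)$ and changes by
\[
2\gamma\,(\partial_yf_0\,\partial_x^2f_0)(0,0)\,y^{n+1}+\bigO(y^{n+2}).
\]
In either case the coefficient of $\gamma$ is not zero. So we can choose the Taylor coefficients of $c$ recursively and, by Borel's lemma, obtain $c$ such that $\cE(c)$ vanishes to infinite order at $0$.

Pass to the normal coordinates based on this curve. Its curvature is $\bigO(y^\infty)$ and is now given by the above formula with $c=0$. Hence $\partial_xV(0,y)$ vanishes to infinite order, and this persists under changes of the variable $y$ alone. Write $V(0,y)=f(y)^2$ and $\omega=f'(0)>0$. In the new variable $y\exp\int_0^y(\omega/f(u)-1/u)\,du$ we have $V(0,y)=\omega^2y^2$. Replacing $L$ by $\omega^{-2}L$ and $x$ by $\omega x$ makes $\omega=1$. Taylor's formula in $x$, for $V$ or for $f_0$, gives the stated expressions, with $\alpha(0,0)>0$ and $\alpha(0,0) \neq 0$ respectively. A linear change of $y$ makes $\alpha(0,0)=1$.
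\end{proof}

\section{The symplectic regime}\label{s:symplectic}

In this section $d$ is arbitrary, $L$ is nondegenerate and $\Sigma$ is symplectic. Our goal is \eqref{eq:goal}. Let $F$ be $R$-regular, and set
\[
T = F(h^2L), \qquad K = T\delta_z, \qquad t = hR .
\]
One should think of $t$ as the time for which waves propagate. All the estimates below are uniform in $h$, $R$, $F$ and $z$.

We call $A \in \Psi_h^1$ \emph{tangent} if $[A,D_j] \in h\cP_1$ for all $j$. Since $[A,\Psi^0_h] \subseteq h\Psi_h^0$, this implies
\begin{equation}\label{eq:tangent}
[A,\cP_m] \subseteq h\cP_m \qquad (m \in \NN).
\end{equation}
Every element of $\Psi_h^0$ is tangent. By Lemma \ref{lem:dirac}, so is every $A \in \Psi^1_h$ whose principal symbol has the form $b^\sharp$ for $|\xi| \geq 1$.

\begin{lemma}\label{lem:commutators}
Let $A_1,\dots,A_k$ be tangent and $m \in \NN$. Then
\begin{equation}\label{eq:leibniz}
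\|A_1 \cdots A_k T u\|_{\cH^m} \lesssim R \sum_{E \subseteq \{1,\dots,k\}} t^{k-|E|} \, \|A_E u\|_{\cH^{-m}},
\end{equation}
where $A_E$ is the ordered product of the $A_i$ with $i \in E$.
\end{lemma}

\begin{proof}
Let $G=(1+h^2L)^{-1}$. Both $G$ and $e^{i\tau G}$ preserve $C^\infty(M)$, and $[A,G]=-G[A,h^2L]G$. By \eqref{eq:tangent}, \eqref{eq:Pbounded} and induction, any $j$-fold commutator of $G$ with tangent operators has norm $\lesssim h^j$ from $\cH^l$ to $\cH^{l+2}$, for all $l \in \ZZ$. Iterating the identity
\[
[A,e^{i\tau G}] = i\int_0^\tau e^{i\tau' G}\,[A,G]\,e^{i(\tau-\tau')G} \,d\tau',
\]
we see that the $j$-fold commutators of $e^{i\tau G}$ have norm $\lesssim h^j(1+|\tau|)^j$ on $L^2$.

Now $T=G^m F_1(G) G^m$, where $F_1(u)=u^{-2m}F(u^{-1}-1)$ is supported in $[1/5,4/5]$ and $|\widehat{F_1}(\tau)| \lesssim_n (1+|\tau|/R)^{-n}$ for all $n$. By Fourier inversion, the $j$-fold commutators of $T$ have norm $\lesssim h^jR^{j+1}=Rt^j$ from $\cH^{-m}$ to $\cH^m$. Finally, $A_1\cdots A_kT$ is the sum over $E$ of the operators $\bigl((\prod_{i \notin E}\ad A_i)\,T\bigr)A_E$.
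\end{proof}

Let $Y$ be a smooth vector field, with symbol $b$, and let $g \in C^\infty(M)$. By \eqref{eq:sharp},
\[
(gb)^\sharp = gb + \sum_j c_j a_j \, g + \sum_{j,k} c_{jk} a_j \, X_kg,
\]
where $c_j$ and $c_{jk}$ are homogeneous of degree $0$ and do not depend on $g$. Cut off these coefficients near $\xi=0$ and quantise them. We obtain $P_0,\dots,P_N \in \cP_1$, depending only on $Y$, such that
\begin{equation}\label{eq:AYg}
A_{Y,g} = -ihY \circ g + P_0 \circ g + \sum_{k=1}^N P_k \circ (X_kg) \quad \text{is tangent},
\end{equation}
uniformly for $g$ in a bounded subset of $C^\infty(M)$.

Next we introduce coordinates $x_1,\dots,x_d$ centred at $z$. They are obtained from a fixed finite atlas by a translation and a rotation, so that
\[
\sum_j (X_jx_i)(z)\,(X_jx_l)(z) = \sigma_i^2\,\delta_{il}, \qquad 0 \leq \sigma_i \lesssim 1 .
\]
For $I \subseteq \{1,\dots,d\}$ we set
\[
v_I = \prod_{i \notin I} h(\sigma_i+h), \qquad v = v_\emptyset .
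\]

\begin{lemma}\label{lem:sobolev}
For all $I \subseteq \{1,\dots,d\}$, $\eta \geq 1/h$ and $u \in C^\infty(M)$,
\[
|u(z)| \lesssim \eta^{|I|/2} \, v_I^{-1/2} \sum_{|\alpha| \leq 2d} \ \sum_{j \leq |I|} \eta^{-j} \, \|D^\alpha u\|_{H^j}.
\]
In particular,
\begin{equation}\label{eq:delta}
\|K\|_2 \lesssim \|\delta_z\|_{\cH^{-2d}} \lesssim v^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $l_i=1/\eta$ for $i \in I$ and $l_i=h(\sigma_i+h)$ otherwise. Take a box about $z$, inside the chart, with sides $\simeq l_i$; on it $|x| \lesssim h$. By the one-dimensional Sobolev inequality in each variable, $|u(z)|$ is bounded by a multiple of $\prod_i l_i^{-1/2}$ times the sum of the $L^2$ norms, on the box, of the functions $\prod_{i \in E}(l_i\partial_i)\,u$, where $E \subseteq \{1,\dots,d\}$.

Call a function $c$ on the box admissible if $|\partial^\gamma c| \lesssim_\gamma h^{-|\gamma|}$ for all $\gamma$. This class is preserved by $D_j$ and by $\eta^{-1}\partial_i$. So it is enough to show that $h(\sigma_i+h)\partial_i$ is a combination of the $D^\alpha$, $|\alpha| \leq 2$, with admissible coefficients; the derivatives with $i \in I$ are then applied last. For $h^2\partial_i$ this holds because the $X_j$ and $[X_j,X_k]$ span $TM$. If $\sigma_i>0$, set $e_j=(X_jx_i)(z)/\sigma_i$, so that $|e_j| \leq 1$. The field $\sigma_i\partial_i-\sum_j e_jX_j$ vanishes at $z$. Hence $h$ times this field is a combination of the $h^2\partial_l$ with admissible coefficients, as required.

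The case $I=\emptyset$, duality and the spectral theorem give \eqref{eq:delta}.
\end{proof}

Our first main estimate controls the part of $K$ with frequency at most $\eta$.

\begin{proposition}\label{prp:low}
Let $\phi$ be a Schwartz function, $\Pi_\eta=\phi(\sqrt{\Delta}/\eta)$ and $\epsilon>0$. For all $I \subseteq \{1,\dots,d\}$ and $\eta \geq \max\{R,1/h\}$,
\[
\|\Pi_\eta K\|_2 \lesssim_{\epsilon,\phi} R^\epsilon \, \eta^{|I|/2} \, v_I^{-1/2}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:AYg} with $g=1$, for every vector field $Y$ the operator $hY$ is the sum of a tangent operator and an element of $\cP_1$. By \eqref{eq:tangent}, a product $(hY_1)\cdots(hY_k)D^\alpha$ is then a sum of terms $PA_1\cdots A_j$, with $P \in \cP$, $j \leq k$ and $A_i$ tangent.

Let $\|f\|_2=1$. We have $h\eta \geq \max\{t,1\}$ and $\|A_E\Pi_\eta f\|_2 \lesssim (h\eta)^{|E|}$. So \eqref{eq:leibniz} and \eqref{eq:Pbounded} give
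\[
\|D^\alpha T\Pi_\eta f\|_{H^k} \lesssim_k R\,\eta^k \qquad (k \in \NN).
\]
On the other hand, $\|D^\alpha T\Pi_\eta f\|_2 \lesssim 1$ by the spectral theorem. Interpolating, with $k \geq \max\{d,d/\epsilon\}$, we get $\|D^\alpha T\Pi_\eta f\|_{H^j} \lesssim R^\epsilon\eta^j$ for $j \leq d$. Lemma \ref{lem:sobolev} now bounds $|T\Pi_\eta f(z)|$ by a multiple of $R^\epsilon\eta^{|I|/2}v_I^{-1/2}$. The same holds for $\overline{F}$ and $\overline{\phi}$, and the result follows by duality.
\end{proof}

The second estimate says that, for suitable weights $g$, the local frequency of $K$ is at most about $R/|g|$.

\begin{proposition}\label{prp:weights}
Let $g$ range over a bounded subset of $C^\infty(M)$, with $g(z)=0$ and $|X_jg(z)| \leq t$ for all $j$. Then, for all $k \in \NN$,
\[
\|g^{2k}\Delta^kK\|_2 \lesssim_k R^{2k+1} \, v^{-1/2}.
\]
\end{proposition}

\begin{proof}
Call a tangent operator $A$ \emph{small} if $A\delta_z=tP\delta_z$ for some $P \in \cP_1$. The multiplications by $g$, by $X_jg$ and by the constant $h=t/R$ are small. By \eqref{eq:AYg}, so is $A_{Y,g}$. Hence, for every vector field $Y$, the operator $hgY$ is a sum of terms $PA$ with $P \in \cP_1$ and $A$ small.

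If $A$ is small and $P \in \cP$, then $AP=PA+P'h$ with $P' \in \cP$, by \eqref{eq:tangent}. This has two consequences, both by induction. First, $(hgY_1)\cdots(hgY_k)$ is a sum of terms $PA_1\cdots A_k$, with $P \in \cP$ and exactly $k$ small factors $A_i$. Second, a product of $j$ small operators maps $\delta_z$ into $t^j\cP\delta_z$.

By the latter fact, \eqref{eq:Pbounded} and \eqref{eq:delta}, we have $\|A_E\delta_z\|_{\cH^{-m}} \lesssim t^{|E|}v^{-1/2}$ for $m$ large. So \eqref{eq:leibniz} yields $\|PA_1\cdots A_kK\|_2 \lesssim Rt^kv^{-1/2}$. Dividing by $h^k$,
\[
\|(gY_1)\cdots(gY_k)K\|_2 \lesssim R^{k+1}v^{-1/2}.
\]
To conclude, note that $g^{2k}\Delta^k$ is a combination, with bounded coefficients, of products of at most $2k$ operators of the form $gY$. This follows by induction from the identity $g^jY=(gY) \circ g^{j-1}-(j-1)(Yg)\,g^{j-1}$.
\end{proof}

The two propositions combine to give the required $L^1$ bound.

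\begin{corollary}\label{cor:L1}
If $L$ is nondegenerate and $\Sigma$ is symplectic, then \eqref{eq:goal} holds.
\end{corollary}

\begin{proof}
Let $\rho=tR^\epsilon$, $B=B(z,\rho)$, $I=\{i \tc \sigma_i \leq t\}$ and $n=|I|$. Take a cutoff $\chi$, with values in $[0,1]$, supported in the chart and equal to $1$ on a ball of fixed radius about $z$. The functions $1-\chi$ and $\chi x_i$, $i \in I$, satisfy the assumptions of Proposition \ref{prp:weights}. Let $\gamma$ be the maximum of their absolute values. It is uniformly Lipschitz for the Riemannian distance.

We claim that $\gamma \lesssim \min\{1,\rho^2\}$ on $B$, that $\mu(B) \lesssim R^{4d}v$, and that
\begin{equation}\label{eq:volume}
\mu(B \cap \{\gamma \leq \nu\}) \lesssim \nu^n \prod_{i \notin I}\rho(\sigma_i+\rho) \lesssim \nu^n R^{d-n+2d\epsilon} \, v_I \qquad (\nu>0).
\end{equation}
If $\rho$ is below a small constant, then $\chi=1$ and $|X_jx_i| \lesssim \sigma_i+\rho$ on $B$. Thus $|x_i| \lesssim \rho(\sigma_i+\rho)$ on $B$, which gives the bound for $\gamma$ and the first inequality in \eqref{eq:volume}. If $\rho \gtrsim 1$, these follow from $\gamma \lesssim 1$ and $\mu\{\gamma \leq \nu\} \lesssim \nu^n$. In both cases $\mu(B) \lesssim \prod_i \rho(\sigma_i+\rho) \leq (\rho/h)^{2d}v$. The second inequality in \eqref{eq:volume} holds because $\rho \leq R^\epsilon\sigma_i$ for $i \notin I$. This proves the claim.

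Since $v \geq h^{2n}v_I$, the Cauchy--Schwarz inequality, \eqref{eq:delta} and \eqref{eq:volume} give
\[
\int_{B \cap \{\gamma \leq Rh^2\}} |K| \,d\mu \lesssim R^{d/2+d\epsilon}.
\]
The rest of $B$ is covered by the shells $B_\nu=B \cap \{\nu<\gamma \leq 2\nu\}$, where $\nu=2^jRh^2$, $j \in \NN$, and $\nu \lesssim \min\{1,\rho^2\}$. There are $\bigO(\log R)$ of them, as $\rho^2/(Rh^2)=R^{1+2\epsilon}$. For each shell let
\[
\eta=C_0R^{1+\epsilon}/\nu .
\]
Since $\nu \lesssim \min\{1,\rho\}$, a large constant $C_0$ ensures that $\eta \geq \max\{R,1/h\}$. It also ensures that $\gamma>\nu/2$ on the Riemannian $\eta^{-1}$-neighbourhood of $B_\nu$.

Fix $k$ with $2k\epsilon \geq 2d+1$. Choose an even Schwartz function $\phi$, with Fourier transform supported in $[-1,1]$, such that $1-\phi(\tau)=\tau^{2k}\phi_1(\tau)$ with $\phi_1$ smooth. Then $\phi_1$ is even, bounded on $\RR$, and of exponential type at most $1$. By finite propagation speed, $\phi_1(\sqrt{\Delta}/\eta)$ enlarges supports by at most $1/\eta$. So, by Proposition \ref{prp:weights},
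\[
\|(1-\Pi_\eta)K\|_{L^2(B_\nu)} \lesssim \eta^{-2k}\|\Delta^kK\|_{L^2(\gamma>\nu/2)} \lesssim (\eta\nu)^{-2k}R^{2k+1}v^{-1/2} \lesssim R^{-2d}v^{-1/2}.
\]
The $L^1$ norm of $(1-\Pi_\eta)K$ on $B_\nu$ is therefore bounded. Finally, Proposition \ref{prp:low} and \eqref{eq:volume} give
\[
\int_{B_\nu}|\Pi_\eta K| \,d\mu \lesssim R^\epsilon \bigl((\eta\nu)^nR^{d-n+2d\epsilon}\bigr)^{1/2} \lesssim R^{d/2+(2d+1)\epsilon}.
\]
Summing over the shells completes the proof.
\end{proof}

Corollary \ref{cor:L1}, Lemma \ref{lem:reduction} and the lower bound in \eqref{eq:known} prove Theorem \ref{thm:symplectic}, and with it the first part of Theorem \ref{thm:main}.

\section{The escape regime}\label{s:escape}

We return to $d=2$ and prove the lower bounds. The following statement covers both normal forms of Lemma \ref{lem:normalform}.

\begin{proposition}\label{prp:escape}
Let $L$ be a sub-Laplacian on a closed surface. Suppose that, in some chart containing the origin, $a=\xi^2+V\eta^2$, where either
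\begin{enumerate}[label=(\alph*)]
\item $V=y^2+e(y)\,x+\alpha(x,y)\,x^k$ with $k=2$, or
\item $V=\bigl(y+e(y)\,x+\frac12\alpha(x,y)\,x^k\bigr)^2$ with $k \geq 2$ even,
\end{enumerate}
and $\alpha,e$ are as in Lemma \ref{lem:normalform}. Let $n=2$ in case (a) and $n=k+2$ in case (b). Then
\[
\thr_p(L) \geq \frac{n+3}{2}\left(\frac1p-\frac12\right) \qquad (1<p \leq 2).
\]
\end{proposition}

We begin by rescaling. Let $d\mu=m(x,y)\,dx\,dy$, and put $y=e^r$ in the region $y>0$. Multiplication by $(my)^{1/2}$ is an isometry from $L^2(\mu)$ to $L^2(dx\,dr)$, and transforms $L$ into
\begin{equation}\label{eq:Ltilde}
\tilde L = -\partial_x^2-\partial_r\Gamma\partial_r+q, \qquad \Gamma=V/y^2,
\end{equation}
where $q=(my)^{-1/2}(\partial_x^2+\partial_r\Gamma\partial_r)(my)^{1/2}$.

Fix $\epsilon \in (0,1/10)$, let $\lambda$ be large, and set $\beta=\lambda^{-\epsilon}$. From now on constants may depend on $\epsilon$. The width $w=w(r)$ of the beam is defined by
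\[
y=\lambda w^2 \quad \text{in case (a)}, \qquad y=\lambda^2w^{k+2} \quad \text{in case (b)},
\]
so that $\partial_rw=w/n$. We work on the interval
\[
J=\{r \tc \lambda^{-1+\epsilon} \leq w(r) \leq \lambda^{-1/2-\epsilon}\},
\]
whose length is $\simeq \log\lambda$. Set $\zeta=x/w$ and $\theta=(\lambda w)^{-2}$. On $J$,
\begin{equation}\label{eq:small}
\theta \leq \beta^2, \qquad y \leq \lambda w^2 \leq \beta^2 .
\end{equation}
Moreover $\Gamma=1+\theta b$. Here $b=\alpha\zeta^2+ew^{-1}\zeta$ in case (a), while in case (b) $b=b_1+\theta b_1^2/4$ with $b_1=\alpha\zeta^k+2ew^{1-k}\zeta$.

Let $\Lambda=\beta^{-1/(2k)}$. Note that $e(y)=\bigO(\lambda^{-\infty})$ and $\alpha-1=\bigO(w|\zeta|+y)$. Hence, by \eqref{eq:small},
\begin{equation}\label{eq:coeff}
b=\zeta^k+\bigO(\beta), \qquad \Gamma=1+\bigO(\beta), \qquad q=\bigO(1) \qquad (r \in J,\ |\zeta| \leq 4\Lambda).
\end{equation}
The bounds for the remainders persist after applying $\partial_r$, $\partial_\zeta$ and $\zeta\partial_\zeta$ any number of times.

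The energy will be $\lambda^2E$, where $|E-1| \leq 2\beta$. We denote by $\cS$ the class of the families $\psi(\zeta;r,E)$ such that each Schwartz seminorm in $\zeta$ of each derivative $\partial_r^i(\beta\partial_E)^j\psi$ is bounded, uniformly in $r \in J$, $E$ and large $\lambda$. We also fix $\chi \in C_c^\infty(-2,2)$, with $0 \leq \chi \leq 1$ and $\chi=1$ on $[-1,1]$. The oscillator $H_0=-\partial_\zeta^2+\zeta^k$ has a simple lowest eigenvalue $\nu_0$. Its normalised positive eigenfunction $\varphi_0$ is a Schwartz function.

\begin{lemma}\label{lem:quasimode}
There are a real function $\kappa(r,E)$, with $\kappa-\sqrt{E}=\bigO(\beta^2)$ together with all its derivatives, and $\psi \in \varphi_0+\beta\cS$, supported in $|\zeta| \leq 2\Lambda$, with the following property. If $\partial_r\Phi(r,E)=\kappa(r,E)$, then
\[
(\tilde L-\lambda^2E)\bigl(e^{i\lambda\Phi}w^{-1/2}\psi\bigr)=\lambda\beta\,e^{i\lambda\Phi}w^{-1/2}\psi_*, \qquad \psi_* \in \cS .
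\]
\end{lemma}

\begin{proof}
Let $W=\chi(\zeta/(2\Lambda))\,(b-\zeta^k)$. By \eqref{eq:coeff}, $W$ and all its derivatives in $(\zeta,r)$ are $\bigO(\beta)$. For $\kappa$ near $1$, let $\nu(r,\kappa)$ and $\varphi(\zeta;r,\kappa)$ be the lowest eigenvalue and the normalised positive eigenfunction of
\[
H=-\partial_\zeta^2+\kappa^2(\zeta^k+W).
\]
For each $j \in \NN$, the operator $H-H_0$ is bounded from the domain of $H_0^{j+1}$ to that of $H_0^j$, with norm $\bigO(|\kappa-1|+\beta)$, and its $r$-derivatives have norm $\bigO(\beta)$. These domains define the Schwartz topology. By regular perturbation theory for a simple eigenvalue, $(\nu,\varphi)$ is a smooth function of the perturbation $H-H_0$ in each of these norms. In particular $\nu$ has bounded derivatives.

Since $\theta$ and its derivatives are $\bigO(\beta^2)$, the equation
\begin{equation}\label{eq:dispersion}
\kappa^2+\theta\,\nu(r,\kappa)=E
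\end{equation}
has a solution $\kappa(r,E)$ as in the statement. With this choice $\varphi \in \varphi_0+\beta\cS$. Also, $\kappa-1$ and $\nu-\nu_0$ are $\bigO(\beta)$, and remain so under $\partial_r$ and $\beta\partial_E$.

Differentiation in $r$ at fixed $x$ takes $w^{-1/2}\psi$ to $w^{-1/2}\cD\psi$, where
\[
\cD=\partial_r-n^{-1}(\zeta\partial_\zeta+1/2).
\]
As $\zeta\partial_\zeta+1/2$ is skew-symmetric, $\cD\varphi_0$ is orthogonal to $\varphi_0$. So there is a Schwartz function $\varphi_1$, independent of all parameters, with $(H_0-\nu_0)\varphi_1=2\cD\varphi_0$. We set
\[
\psi=\chi(\zeta/\Lambda)\,(\varphi+i\lambda w^2\varphi_1).
\]
The cutoff changes this function by an element of $\lambda^{-j}\cS$, for every $j$. Thus $\psi \in \varphi_0+\beta\cS$, by \eqref{eq:small}.

On the support of $\psi$ we have $-\partial_x^2+\lambda^2(\kappa^2\Gamma-E)=w^{-2}(H-\nu)$, by \eqref{eq:dispersion}. Therefore \eqref{eq:Ltilde} gives
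\[
\lambda\beta\,\psi_*=w^{-2}(H-\nu)\psi-i\lambda\bigl(2\kappa\Gamma\,\cD\psi+(\kappa\Gamma)'\psi\bigr)-\cD(\Gamma\cD\psi)+q\psi,
\]
where the prime stands for $\partial_r-n^{-1}\zeta\partial_\zeta$. Modulo $\lambda\beta\cS$, the first term equals $i\lambda(H-\nu)\varphi_1$, hence $2i\lambda\cD\varphi_0$. By \eqref{eq:coeff}, the second equals $-2i\lambda\cD\varphi_0$ modulo the same class. The last two terms belong to $\cS$. So $\psi_* \in \cS$.
\end{proof}

We now superpose these quasimodes. Let $r_0=\min J+3$ and $\Phi(r,E)=\int_{r_0}^r\kappa(r',E)\,dr'$. Define $r_t$ by $\partial_E\Phi(r_t,1)=t$, for $0 \leq t \leq t_*$, where $r_{t_*}=\max J-3$. Since $\partial_E\kappa \simeq 1$, we have $r_t-r_0 \simeq t$ and $t_* \simeq \log\lambda$. For $f \in \cS$ put
\[
\mathcal{I}_t f=(\lambda/\beta)^{1/2}\,w^{-1/2}\int e^{i\lambda(\Phi(r,E)-tE)}\,\chi\Bigl(\frac{E-1}{\beta}\Bigr)\,f(\zeta;r,E)\,dE .
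\]
This wave packet is centred at $r_t$ and has length $\ell_t=(\lambda\beta)^{-1}+\beta t$, in the following sense.

\begin{lemma}\label{lem:packet}
For all $f \in \cS$, $j \in \NN$, $t \in [0,t_*]$ and $r \in J$,
\[
|\mathcal{I}_tf| \lesssim_j (w\ell_t)^{-1/2}\,(1+|r-r_t|/\ell_t)^{-j}\,(1+|\zeta|)^{-j}.
\]
\end{lemma}

\begin{proof}
Substitute $E=1+\beta u$. The factor in front of the integral becomes $(\lambda\beta/w)^{1/2}$, and all the $u$-derivatives of the amplitude are $\bigO((1+|\zeta|)^{-j})$. The derivatives of the phase of order at least two are $\bigO(\lambda\beta^2|r-r_0|)$, and the second has exactly this size. The first derivative at $u=0$ has size $\lambda\beta|r-r_t|$. Note also that $|r-r_0| \lesssim t+|r-r_t|$.

If $|r-r_t| \geq C\ell_t$ with $C$ large, then the first derivative has size $\lambda\beta|r-r_t|$ for all $|u| \leq 2$, and it dominates the higher ones. Integration by parts gains any power of $(\lambda\beta|r-r_t|)^{-1}$. This suffices, because $\lambda\beta\ell_t \geq 1$.

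Let $|r-r_t| \leq C\ell_t$. If $\lambda\beta^2t \leq 1$, then $\ell_t \simeq (\lambda\beta)^{-1}$ and the trivial bound is enough. Otherwise $\ell_t \simeq \beta t$ and $|r-r_0| \simeq t$. Van der Corput's lemma then gains the factor $(\lambda\beta^2t)^{-1/2} \simeq (\lambda\beta\ell_t)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:escape}]
Let $\chi_J(r)$ be a cutoff with bounded derivatives, supported in the interior of $J$ and equal to $1$ at distance at least $1$ from its endpoints. Define
\[
u_t=(my)^{-1/2}\,\chi_J\,\mathcal{I}_t\psi .
\]
For large $\lambda$ this is a smooth function on $M$, supported in the chart.

Since $\ell_t \lesssim \beta\log\lambda$, Lemma \ref{lem:packet} shows that all the functions $\mathcal{I}_tf$, $f \in \cS$, are $\bigO(\lambda^{-\infty})$ where $|r-r_t| \geq 1$. In particular, the terms in which $\chi_J$ is differentiated are negligible. Where $|r-r_t| \leq 1$, the quantities $y$ and $w$ are comparable to their values at $r_t$. As $d\mu=myw\,d\zeta\,dr$, we obtain
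\begin{equation}\label{eq:Lp}
\|u_t\|_p \lesssim_p \omega_t^{1/p-1/2} \quad (1 \leq p<\infty), \qquad \omega_t=y(r_t)\,w(r_t)\,\ell_t .
\end{equation}
If $|r-r_0| \leq c\ell_0$ with $c$ small, then the phase in $\mathcal{I}_0\psi$ varies by $\bigO(c)$ on the interval of integration. So $|\mathcal{I}_0\psi| \gtrsim (w\ell_0)^{-1/2}$ there for $|\zeta| \leq 1$, whence $\|u_0\|_2 \simeq 1$.

By Lemma \ref{lem:quasimode},
\[
(\lambda^{-1}\tilde L-i\partial_t)\,\mathcal{I}_t\psi=\beta\,\mathcal{I}_t\psi_*, \qquad
(\lambda^{-2}\tilde L-1)\,\mathcal{I}_0\psi=\mathcal{I}_0\bigl((E-1)\psi+\lambda^{-1}\beta\psi_*\bigr).
\]
Hence, by Lemma \ref{lem:packet},
\begin{equation}\label{eq:errors}
\|(\lambda^{-1}L-i\partial_t)u_t\|_2 \lesssim \beta, \qquad \|(\lambda^{-2}L-1)u_0\|_2 \lesssim \beta .
\end{equation}
Consider the multiplier
\[
F(\tau)=\chi\bigl(4(\lambda^{-2}\tau-1)\bigr)\,e^{-it_*\tau/\lambda},
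\]
which satisfies $\|F\|_{s,\sloc} \lesssim_s (\lambda\log\lambda)^s$. By \eqref{eq:errors}, Duhamel's formula and the spectral theorem,
\[
\|e^{-it_*L/\lambda}u_0-u_{t_*}\|_2+\|F(L)u_0-u_{t_*}\|_2 \lesssim \beta\log\lambda .
\]
The right-hand side tends to $0$, so $|\langle F(L)u_0,u_{t_*}\rangle| \gtrsim 1$. By H\"older's inequality and \eqref{eq:Lp},
\[
\|F(L)\|_{p \to p} \gtrsim (\omega_{t_*}/\omega_0)^{1/p-1/2} \qquad (1<p \leq 2).
\]
Finally, $y$ is proportional to $w^n$, while $w(r_{t_*})/w(r_0) \simeq \lambda^{1/2-2\epsilon}$ and $\ell_{t_*}/\ell_0 \geq \lambda^{1-2\epsilon}$. Therefore
\[
\omega_{t_*}/\omega_0 \gtrsim \lambda^{(n+3)/2-2(n+2)\epsilon}.
\]
We conclude by letting $\lambda \to \infty$ and then $\epsilon \to 0$.
\end{proof}

The second part of Theorem \ref{thm:main} now follows from Lemma \ref{lem:normalform}, since the thresholds do not change when $L$ is multiplied by a positive constant. If there is a tangency point, then $Q=4$ and case (b) applies with $n=4$. If there is none, then there is an isolated point, $Q=3$, and case (a) applies with $n=2$. In both situations $(n+3)/2=Q-1/2$. Letting $p \to 1$ gives $\thr(L) \geq Q/2-1/4$, and the upper bound is \eqref{eq:known}.

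Tangencies of higher order show that $\thr(L)$ admits no upper bound in terms of the topological dimension, even for real-analytic operators on a surface.

\begin{corollary}\label{cor:unbounded}
Let $k \geq 2$ be even, and let $L$ be the sub-Laplacian on $(\RR/2\pi\ZZ)^2$ associated with $X_1=\partial_x$ and $X_2=(\sin y+\sin^kx)\,\partial_y$. Then $\thr(L) \geq (k+5)/4$.
\end{corollary}

\begin{proof}
The bracket condition holds because the coefficient of $X_2$ is, for each $y$, a nonconstant analytic function of $x$. In the variable $u=\tan(y/2)$ we have $X_2=\bigl(u+\frac12(1+u^2)\sin^kx\bigr)\partial_u$. So case (b) of Proposition \ref{prp:escape} applies, with $n=k+2$.
\end{proof}

\end{document}
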